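\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VV}{\mathsf{V}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\dk}{\frac{\mathrm{d}k}{(2\pi)^3}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Hypothesis}
\numberwithin{equation}{section}

\begin{document}
\title[Polarons at critical repulsion]{Quasi-classical ground states of many particles. Stability and Dyson's law for polarons at critical repulsion}
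\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ non-relativistic particles linearly coupled to a quantized scalar field. We bound the ground state energy from below by the minimal energy of product states with a coherent field, up to an arbitrarily small loss of kinetic energy and an error proportional to $N$. The bound does not depend on the statistics or on the interaction between the particles. For Fr\"ohlich polarons with coupling constant $\alpha$ and Coulomb repulsion $U$, it shows that the Pekar--Tomasevich approximation becomes exact at strong coupling, uniformly in $N$ and $U$. We then settle the borderline case $U=2\alpha$ of the stability problem for many polarons. Fermions are stable. Bosons obey Dyson's $N^{7/5}$ law, and we determine its constant. We also prove that the energy per boson diverges like $(U-2\alpha)^{-1/2}$ as $U\downarrow2\alpha$, and we identify the coefficient.
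\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with $N$ non-relativistic particles which interact with each other and with a quantized scalar field. The state space is $\mathcal{H}_{\mathrm{el}}\otimes\mathcal{H}_{\mathrm{f}}$, with $\mathcal{H}_{\mathrm{f}}$ the symmetric Fock space over $L^2(\R^3)$, and the Hamiltonian is of Pauli-Fierz type,
\begin{equation*}
\mathbb{H}_N=H_{\mathrm{el}}\otimes\mathbf{I}_{\mathrm{f}}+\mathbf{I}_{\mathrm{el}}\otimes\mathbb{H}_{\mathrm{f}}+\mathbb{H}_{\mathrm{int}},
\end{equation*}
with $\mathbb{H}_{\mathrm{int}}$ linear in the field. We denote its ground state energy by $E_N$. Minimizing only over products of a state of the particles and a coherent state of the field gives the \emph{quasi-classical energy} $E_N^{\qc}\ge E_N$.

For one particle, Breteaux, Faupin and Payet \cite{BFP} studied the quasi-classical problem without infrared or ultraviolet cutoff. They also computed, for regular interactions and to second order in the coupling constant, the difference
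\begin{equation}\label{eq:diff}
E_N^{\qc}-E_N .
\end{equation}
At fixed $N$, this difference is negligible in the quasi-classical limit \cite{CFO}, which for the polaron is the strong coupling limit \cite{DV,LT,MS,AL}. For a single polaron its leading term is known \cite{BS}. These results do not tell whether product states describe a large system correctly, and in particular whether they predict its stability.

The main example is a system of $N$ Fr\"ohlich polarons, where an attraction of strength $2\alpha$ mediated by the field competes with a Coulomb repulsion of strength $U$. Griesemer and M{\o}ller \cite{GM} showed that $E_N/N\to-\infty$ if $U<2\alpha$, even for fermions. Frank, Lieb, Seiringer and Thomas \cite{FLST} proved that $E_N\ge-CN$ if $U>2\alpha$, even for bosons. Their proof uses the excess repulsion $U-2\alpha$. At the \emph{critical repulsion} $U=2\alpha$, the order of magnitude of the energy has, to our knowledge, been determined only for product states. In this approximation fermions are stable \cite{GM}. For bosons, Benguria, Frank and Lieb \cite{BFL} proved that $E_N^{\qc}$ is of order $-N^{7/5}$, with upper and lower bounds which differ by a factor $2^{2/5}$.

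We solve the critical case for the quantized field. Fermions are stable. For bosons, $N^{-7/5}E_N$ and $N^{-7/5}E_N^{\qc}$ converge to the same limit, which is the upper bound of \cite{BFL}. We also describe the transition from stability to collapse: it takes place in a window $|U-2\alpha|\sim N^{-4/5}$, and the energy per particle in the thermodynamic limit diverges with exponent $1/2$.

There are two independent parts in the proof. The first one is an estimate of \eqref{eq:diff} with an error \emph{linear in $N$}, valid for a general class of linear couplings. Using a transportation inequality, we write the field in an arbitrary state as the sum of a classical field and of a field which has exactly the vacuum distribution. The latter acts on the particles as a random one-body potential, and only the mean of its local strength matters. The second part is a sharp lower bound for a charged Bose gas in an arbitrary neutralizing background.

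The model is described in Section \ref{subsec:model} and the results are stated in Section \ref{subsec:results}.

\medskip

\noindent\emph{Notations.} We write $\hat f(k)=\int e^{-ikx}f(x)\diff x$ and $p=-i\nabla$. For $m\ge0$,
\begin{equation*}
Y_m(x):=\frac{e^{-m|x|}}{|x|},\qquad D_m(\rho):=\frac12\iint Y_m(x-y)\rho(x)\rho(y)\diff x\diff y,\qquad D:=D_0 .
\end{equation*}
Thus $\hat Y_m(k)=4\pi(k^2+m^2)^{-1}$. We set $V_C:=\sum_{i<j}|x_i-x_j|^{-1}$. For a normalized $N$-particle wave function $u$, we denote by $\gamma_u$ the one-body density matrix, of trace $N$, by $\rho_u$ its density, and by $T(u):=\Tr(-\Delta\gamma_u)$ the kinetic energy. The Hoffmann-Ostenhof inequality states that $\int|\nabla\sqrt\rho|^2\le\Tr(-\Delta\gamma)$ for every $\gamma\ge0$ with density $\rho$. Together with the Sobolev and Hardy--Littlewood--Sobolev inequalities, it gives
\begin{equation}\label{eq:sobolev}
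\|\rho_u\|_{L^3}\le CT(u),\qquad \int\rho_u^{5/4}\le CN^{7/8}T(u)^{3/8},\qquad D(\rho_u)\le CN^{3/2}T(u)^{1/2}.
\end{equation}
The letters $C,c$ stand for positive constants which may change from line to line, and $C_0$ for such a constant when it is universal.

\subsection{Model and assumptions}\label{subsec:model}

\subsubsection{The electronic Hamiltonian}
The space $\mathcal{H}_{\mathrm{el}}$ is either $\bigvee^NL^2(\R^3)$ (bosons) or $\bigwedge^NL^2(\R^3;\mathbb{C}^q)$ (fermions with a fixed number $q$ of spin states), and
\begin{equation*}
H_{\mathrm{el}}:=-\sum_{j=1}^N\Delta_j+\mathcal{V}(x_1,\dots,x_N).
\end{equation*}
The function $\mathcal V$ contains both the external potential and the interaction between the particles.

\begin{assumption}[Conditions on $\mathcal V$]\label{hypV}
The real function $\mathcal V$ is symmetric, its positive part is locally integrable, and its negative part is infinitesimally form bounded with respect to the Laplacian.
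\end{assumption}

Let $\mathcal{U}$ be the set of normalized vectors in the form domain of $H_{\mathrm{el}}$.

\subsubsection{Linearly coupled Pauli-Fierz Hamiltonians}
Given a dispersion relation $\omega$, a coupling function $v$ and a coupling constant $g\neq0$, we set
\begin{equation*}
\mathbb{H}_{\mathrm{f}}:=\mathrm{d}\Gamma(\omega),\qquad \mathbb{H}_{\mathrm{int}}:=g\sum_{j=1}^N\big(a(h_{x_j})+a^*(h_{x_j})\big),\qquad h_x(k):=v(k)e^{-ikx}.
\end{equation*}

\begin{assumption}[Conditions on $\omega$ and $v$]\label{hypv}
The functions $\omega$ and $v$ are real, measurable and even, $\omega>0$ almost everywhere, and
\begin{equation*}
\sigma:=|g|\Big(\int_{\R^3}\frac{v(k)^2}{1+k^2}\diff k\Big)^{1/2}<\infty .
\end{equation*}
\end{assumption}

Let $\mathfrak{h}_c$ be the space of compactly supported $f\in L^2(\R^3)$ such that $\omega^{1/2}f\in L^2(\R^3)$, and let $\Omega$ be the vacuum. The quadratic form of $\mathbb{H}_N$ is well-defined on
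\begin{equation*}
\mathcal{C}:=\mathrm{span}\big\{u\otimes a^*(f_1)\cdots a^*(f_n)\Omega\mid u\in\mathcal U,\ n\ge0,\ f_i\in\mathfrak{h}_c\big\},
\end{equation*}
and we define $E_N$ as its infimum over the unit vectors of $\mathcal C$.

The \emph{Fr\"ohlich model} corresponds to
\begin{equation*}
\omega=1,\qquad g=\sqrt\alpha,\qquad v(k)=\frac{1}{\sqrt2\,\pi|k|},\qquad \mathcal V=UV_C ,
\end{equation*}
with $\alpha>0$ and $U\ge0$. Here $\sigma^2=\alpha$, and $\mathcal C$ is a form core for the Hamiltonian without cutoff. We write $E_N(\alpha,U)$ for its ground state energy. Hypothesis \ref{hypv} also holds for the Nelson and phonon models with an ultraviolet cutoff. It fails for the Nelson model without cutoff, which we do not treat.

\subsubsection{Quasi-classical energy}
If $\Psi_f$ is the coherent state of parameter $f\in\mathfrak{h}_c$, the energy of $u\otimes\Psi_f$ is
\begin{equation*}
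\langle u,H_{\mathrm{el}}u\rangle+\int\omega|f|^2+2g\Real\int vf\,\overline{\hat\rho_u}.
\end{equation*}
The infimum over $f$ of the last two terms is $-\int W|\hat\rho_u|^2$, where $W:=g^2\omega^{-1}v^2$. For $0\le\varepsilon<1$ we set
\begin{equation*}
E_N^{\qc}(\varepsilon):=\inf_{u\in\mathcal U}\Big\{(1-\varepsilon)T(u)+\langle u,\mathcal Vu\rangle-\int W|\hat\rho_u|^2\Big\},\qquad E_N^{\qc}:=E_N^{\qc}(0).
\end{equation*}
For the Fr\"ohlich model, $E_N^{\qc}$ is the \emph{Pekar--Tomasevich energy}
\begin{equation*}
E_N^{\PT}(\alpha,U):=\inf_{u\in\mathcal U}\big\{T(u)+U\langle u,V_Cu\rangle-2\alpha D(\rho_u)\big\}.
\end{equation*}
Placing two trial states far apart shows that $E_N(\alpha,U)$ and $E_N^{\PT}(\alpha,U)$ are subadditive in $N$, see \cite{GM,FLST}. Hence the limit
\begin{equation*}
e(\alpha,U):=\lim_{N\to\infty}\frac{E_N(\alpha,U)}{N}=\inf_N\frac{E_N(\alpha,U)}{N}\in[-\infty,0)
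\end{equation*}
exists, and so does its analogue $e^{\PT}(\alpha,U)$.

\subsection{Main results}\label{subsec:results}

\subsubsection{Comparison with the quasi-classical energy}

\begin{theorem}[Extensive error bound]\label{thm:compare}
Suppose that Hypotheses \ref{hypV} and \ref{hypv} hold. For $0<\varepsilon\le\frac12$ there is a constant $C(\varepsilon,\sigma)$, depending on nothing else, such that, for bosons and for fermions,
\begin{equation*}
E_N^{\qc}(\varepsilon)-C(\varepsilon,\sigma)N\le E_N\le E_N^{\qc}.
\end{equation*}
If $\sigma\le\varepsilon$, one can take $C(\varepsilon,\sigma)=C_\eta\,\sigma^{1-\eta}$, for any $\eta>0$.
\end{theorem}

\begin{corollary}[Fr\"ohlich and Pekar--Tomasevich energies]\label{cor:PT}
The following bounds hold for both statistics, all $N\ge1$ and all $U\ge0$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha>0$ and $0<\varepsilon\le\frac12$, then
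\begin{equation*}
\frac{E_N^{\PT}(\alpha,U)}{1-\varepsilon}-C(\varepsilon,\sqrt\alpha)N\le E_N(\alpha,U)\le E_N^{\PT}(\alpha,U).
\end{equation*}
\item If $\alpha\ge2$ and $\eta>0$, then
\begin{equation*}
1\le\frac{E_N(\alpha,U)}{E_N^{\PT}(\alpha,U)}\le1+C_\eta\,\alpha^{-1+\eta}.
\end{equation*}
\end{enumerate}
\end{corollary}

\begin{remark}
By (ii), the strong coupling limit commutes with the thermodynamic limit. By (i), the two models are stable for the same values of $(\alpha,U)$. When they are unstable, $E_N/E_N^{\PT}\to1$ as $N\to\infty$, however small $\alpha$ is.
\end{remark}

The use of the logarithmic Sobolev inequality to bound a field Hamiltonian from below goes back to Federbush and Gross \cite{Fe,Gr}. Transportation inequalities have been used to control the mean-field approximation of classical partition functions, see \cite{Au}. The proof of Theorem \ref{thm:compare} combines these two ideas with a localization of the particles which respects their statistics, as in \cite{LL}.

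\subsubsection{Fermions at critical repulsion}

\begin{theorem}[Stability]\label{thm:fermions}
For fermions and every $\alpha>0$, there is $C>0$ such that
\begin{equation*}
E_N(\alpha,2\alpha)\ge-CN\qquad\text{for all }N.
\end{equation*}
Moreover $\alpha^{-2}e(\alpha,2\alpha)\to e^{\PT}(1,2)$ as $\alpha\to\infty$.
\end{theorem}

Together with \cite{GM}, this shows that fermionic polarons are stable if and only if $U\ge2\alpha$.

\subsubsection{Bosons at and near critical repulsion}
For $t,y\ge0$, let
\begin{equation*}
G(t,y):=t+y-\sqrt{t^2+2ty}.
\end{equation*}
This function decreases in $t$, increases in $y$, and satisfies $0\le G(t,y)\le y$. Foldy's constant $I_0$ is defined by
\begin{equation}\label{eq:foldy}
\frac12\int G\Big(k^2,\frac{4\pi\nu}{k^2}\Big)\dk=I_0\,\nu^{5/4},\qquad\text{that is,}\quad I_0=\frac25\Big(\frac2\pi\Big)^{1/4}\frac{\Gamma(3/4)}{\Gamma(5/4)}.
\end{equation}
For $\kappa\in\R$ we set
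\begin{equation*}
\mathcal{D}_\kappa(\phi):=\int|\nabla\phi|^2-I_0\int|\phi|^{5/2}+\kappa D(|\phi|^2),\qquad d(\kappa):=\inf_{\phi\in H^1,\ \|\phi\|_{L^2}=1}\mathcal D_\kappa(\phi).
\end{equation*}
The functional $\mathcal D_0$ was introduced by Dyson \cite{Dy} for the two-component charged Bose gas.

\begin{theorem}[Dyson's law]\label{thm:dyson}
Consider bosons and let $\alpha>0$. Then
\begin{equation*}
\lim_{N\to\infty}\frac{E_N(\alpha,2\alpha)}{N^{7/5}}=\lim_{N\to\infty}\frac{E_N^{\PT}(\alpha,2\alpha)}{N^{7/5}}=4\alpha^2d(0)<0 .
\end{equation*}
More generally, if $U=U_N$ is such that $N^{4/5}(1-2\alpha/U_N)\to\kappa\in\R$, both limits exist and are equal to $4\alpha^2d(\kappa)$.
\end{theorem}

Our last result concerns the stable region $U>2\alpha$. It gives the behavior of the optimal constant in the stability bound of \cite{FLST} near the threshold.

\begin{theorem}[Divergence of the energy per particle]\label{thm:exponent}
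The number $d_*:=\inf_{\kappa>0}\sqrt\kappa\,d(\kappa)$ is finite and negative. For bosons and every $\alpha>0$,
\begin{equation*}
\lim_{U\downarrow2\alpha}\sqrt{U-2\alpha}\;e(\alpha,U)=\lim_{U\downarrow2\alpha}\sqrt{U-2\alpha}\;e^{\PT}(\alpha,U)=(2\alpha)^{5/2}d_* .
\end{equation*}
\end{theorem}

Dyson's formula for the two-component gas was proven by Lieb and Solovej \cite{LS2} and Solovej \cite{So}. The lower bound of \cite{BFL} is deduced from it by doubling the number of particles, and this is where the factor $2^{2/5}$ comes from. We argue directly. We borrow the sliding localization of the potential from \cite{CLY}, that of the kinetic energy from \cite{LS2,BFS}, and the completion of Bogoliubov's square from \cite{LS1}. The new difficulty is that the background is the unknown density $\rho_u$, which need not be nearly constant in a box. We handle it by keeping a fraction of the Coulomb energy of the local charge imbalance. We also bound the cubic terms using only that $|x|^{-1}$ is locally square integrable, so that no short-distance cutoff is needed. The trial states for the upper bounds are those of \cite{Dy,So,BFL}.

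\subsection{Organisation of the paper}
Section \ref{sec:prelim} contains localization estimates and two inequalities for Gaussian measures. The main results are proven in Section \ref{sec:proofs}. The lower bound for the energy in one box, used in Section \ref{subsec:lower}, is established in Appendix \ref{app:box}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Localization estimates for the electronic part}\label{subsec:loc}

\begin{lemma}\label{lm:partition}
Let $R\ge1$. There are symmetric Lipschitz functions $F_Y$ on $\R^{3N}$, indexed by the unordered $N$-tuples $Y=\{y_1,\dots,y_N\}$ of points of $R\mathbb{Z}^3$, such that
\begin{equation*}
\sum_YF_Y^2=1,\qquad\sum_Y|\nabla F_Y|^2\le C_0NR^{-2}.
\end{equation*}
At each point of the support of $F_Y$ there is a permutation $\pi$ such that $|x_j-y_{\pi(j)}|\le2R$ for all $j$.
\end{lemma}

\begin{proof}
Let $f\in C_0^\infty([-1,1]^3)$ be real, with $\sum_{y\in\mathbb{Z}^3}f(x-y)^2=1$. Define $F_Y\ge0$ by letting $F_Y^2$ be the sum of $\prod_jf((x_j-y_j)/R)^2$ over the distinct orderings $(y_1,\dots,y_N)$ of $Y$. The gradient bound follows from $|\nabla(\sum_if_i^2)^{1/2}|^2\le\sum_i|\nabla f_i|^2$.
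\end{proof}

Given a background density $\rho$ and a real symmetric kernel $w$, we set
\begin{equation*}
\VV[w]:=\sum_{i<j}w(x_i,x_j)-\sum_j\int w(x_j,y)\rho(y)\diff y+\frac12\iint w(x,y)\rho(x)\rho(y)\diff x\diff y .
\end{equation*}
If $w$ is bounded and continuous, then
\begin{equation}\label{eq:onsager}
\VV[w]=\frac12\iint w\diff\varrho\diff\varrho-\frac12\sum_jw(x_j,x_j),\qquad\varrho:=\sum_j\delta_{x_j}-\rho .
\end{equation}
Whenever we take the expectation of $\VV[w]$ in a state $u$ on $\R^{3N}$, the background is $\rho=\rho_u$. In particular, the \emph{indirect energy} of $u$ is
\begin{equation*}
X_m(u):=\langle u,\VV[Y_m]u\rangle=\Big\langle u,\sum_{i<j}Y_m(x_i-x_j)u\Big\rangle-D_m(\rho_u).
\end{equation*}

In the next two lemmas, $\chi\in C_0^\infty((-\frac12,\frac12)^3)$ is non-negative, with $\int\chi^2=1$. For $s>0$ and $z\in\R^3$, let $B_z$ be the cube of side $s$ centered at $z$ and let $\chi_z(x):=\chi((x-z)/s)$. We write $\chi_zY_M\chi_z$ for the kernel $\chi_z(x)Y_M(x-y)\chi_z(y)$.

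\begin{lemma}\label{lm:slideV}
There is $c_\chi>0$ such that, if $0\le m\le M/2$ and $Ms\ge c_\chi$, then
\begin{equation*}
X_m(u)\ge s^{-3}\int\langle u,\VV[\chi_zY_M\chi_z]u\rangle\diff z-\frac{MN}{2}.
\end{equation*}
\end{lemma}

\begin{proof}
We have $s^{-3}\int\chi_z(x)\chi_z(y)\diff z=h((x-y)/s)$, where $h$ is smooth and even, $h(0)=1$ and $\hat h=|\hat\chi|^2$. The function $Y_m-h(\cdot/s)Y_M$ is continuous and equals $M-m$ at the origin. By \eqref{eq:onsager}, it suffices to show that its Fourier transform is non-negative. By scaling we may take $M=1$.

Let $f(k)=(1+k^2)^{-1}$. Then $|\nabla^2f(k+q)|\le Cf(k)^2(1+|q|)^4$. Since $(2\pi)^{-3}\hat h$ is an even probability density with rapid decay, Taylor's formula gives, for $s\ge1$,
\begin{equation*}
(2\pi)^{-3}\int f(k-q/s)\hat h(q)\diff q\le f(k)+C_\chi s^{-2}f(k)^2 .
\end{equation*}
On the other hand $(k^2+m^2)^{-1}\ge f(k)+\frac34f(k)^2$ for $m\le\frac12$. This proves the claim for large $s$.
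\end{proof}

Let $\varphi_z:=s^{-3/2}\mathbf{1}_{B_z}$, $P_z:=|\varphi_z\rangle\langle\varphi_z|$ and $Q_z:=\mathbf{1}_{B_z}-P_z$. Let $\Delta_z^{\mathrm{N}}$ be the Neumann Laplacian of $B_z$. For $0<\varepsilon<\frac1{10}$ we define
\begin{equation*}
t(k):=(1-2\varepsilon)(|k|-\varepsilon^2)_+^2,\qquad K_z:=Q_z\chi_z\,t(p)\,\chi_zQ_z-\varepsilon\Delta_z^{\mathrm N}.
\end{equation*}

\begin{lemma}\label{lm:slideT}
If $s$ is large enough, depending on $\varepsilon$ and $\chi$, then
\begin{equation*}
-\Delta\ge s^{-3}\int K_z\diff z+(1-2\varepsilon)\,p^2\,\mathbf{1}_{|p|\le\varepsilon^2/2}.
\end{equation*}
\end{lemma}

\begin{proof}
We have $s^{-3}\int\Delta_z^{\mathrm N}\diff z=\Delta$ as forms. Let $j(q):=\int_{[-1/2,1/2]^3}e^{iqy}\diff y$. By Plancherel's theorem in $z$, the operator $s^{-3}\int Q_z\chi_zt(p)\chi_zQ_z\diff z$ is the Fourier multiplier $F(p)^2$, where
\begin{equation*}
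F(k):=\big\|t(-i\nabla_y/s)^{1/2}\big[\chi(y)\big(e^{isky}-j(sk)\big)\big]\big\|_{L^2(\diff y)} .
\end{equation*}
Since $t(k)\le(1-2\varepsilon)k^2$, we have $F(k)\le\sqrt{1-2\varepsilon}\,|k|+C/s$. For large $s$, this gives $F(k)^2\le(1-\varepsilon)k^2$ when $|k|\ge\varepsilon^2/2$.

Now let $|k|\le\varepsilon^2/2$. The function in brackets vanishes at $k=0$. Its $k$-derivatives are bounded linear combinations of the functions $s\,e^{isky}y_i\chi$ and $s\chi$. As $t(k+q/s)^{1/2}\le C_\varepsilon|q|^2s^{-2}$ for such $k$, we get $F(k)\le C_\varepsilon|k|/s$. Hence $F(k)^2\le\varepsilon k^2$ for large $s$, and the lemma follows.
\end{proof}

\subsection{Some functional inequalities for Gaussian measures}

Let $\EE$ be the expectation with respect to the standard Gaussian measure on $\R^n$. We denote the variable by $\xi$, and the adjoint of $\partial_i$ in the corresponding $L^2$ space by $\partial_i^*$.

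\begin{lemma}\label{lm:transport}
Let $\omega_1,\dots,\omega_n>0$ and let $\Lambda:\R^n\to\R$ be Lipschitz. Then
\begin{equation*}
\sum_i\omega_i\partial_i^*\partial_i+\Lambda\ \ge\ \EE\inf_{f\in\R^n}\Big\{\Lambda(\xi+f)+\frac14\sum_i\omega_if_i^2\Big\}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $n=1$ and $\EE F^2=1$. By Talagrand's inequality \cite{Ta}, there are random variables $\xi$ and $\xi'$, with $\xi$ standard Gaussian and $\xi'$ of density $F^2$ relative to the Gaussian measure, such that the mean of $|\xi'-\xi|^2$ is at most $2\,\EE(F^2\log F^2)$. By Gross's inequality \cite{Gr}, this is at most $4\,\EE|F'|^2$. Therefore $\omega_1\EE|F'|^2+\EE(\Lambda F^2)$ is at least the mean of $\Lambda(\xi')+\frac14\omega_1|\xi'-\xi|^2$, which proves the case $n=1$.

In general we apply this inequality to one variable after the other. The intermediate functions are again Lipschitz, and an infimum of expectations is at least the expectation of the infimum.
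\end{proof}

\begin{lemma}\label{lm:random}
Let $\Theta(x)=\sum_i\xi_i\Theta_i(x)$, where the $\Theta_i$ are real, smooth and bounded with their derivatives. Suppose that $\EE(\Theta(x)^2+|\nabla\Theta(x)|^2)\le\sigma^2$ for all $x$. Let $0<\varepsilon\le\frac12$ and $\varsigma:=\sigma+\sigma^2/\varepsilon$. There is a random function $Z\ge0$, constant on the cubes of the unit lattice, such that
\begin{equation*}
-\varepsilon\Delta+\big((1-\Delta)\Theta\big)(x)\ge-Z(x)\quad\text{on }L^2(\R^3),
\end{equation*}
and $(\EE Z(x)^r)^{1/r}\le C_r(\varsigma+\varepsilon^{-3}\varsigma^4)$ for all $x$ and $2\le r<\infty$.
\end{lemma}

\begin{proof}
Set $S:=|\Theta|+2|\nabla\Theta|^2/\varepsilon$. An integration by parts shows that
\begin{equation*}
\int|u|^2(1-\Delta)\Theta\ge-\frac\varepsilon2\int|\nabla u|^2-\int S|u|^2 .
\end{equation*}
On a unit cube $\Box$, the Gagliardo--Nirenberg and Young inequalities give
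\begin{equation*}
\int_\Box S|u|^2\le\|S\|_{L^2(\Box)}\|u\|^2_{L^4(\Box)}\le\frac\varepsilon2\int_\Box|\nabla u|^2+C_0\big(\|S\|_{L^2(\Box)}+\varepsilon^{-3}\|S\|_{L^2(\Box)}^4\big)\int_\Box|u|^2 .
\end{equation*}
This defines $Z$. Since $\Theta$ is Gaussian, $(\EE S(x)^r)^{1/r}\le C_r\varsigma$ for all $r$, and we conclude by Minkowski's inequality.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Comparison with the quasi-classical energy}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
The upper bound follows by approximating $u\otimes\Psi_f$ by vectors of $\mathcal C$. For the lower bound, let $\Psi\in\mathcal C$. We divide the proof into three steps.

\medskip

\noindent\textbf{Step 1}: We reduce the field to finitely many modes.

The bosons of the field in the state $\Psi$ occupy a finite dimensional subspace $\mathfrak h_0\subset\mathfrak h_c$. We may assume that $\mathfrak h_0$ is invariant under the conjugation $f\mapsto\overline{f(-\,\cdot)}$. Since $\omega$ is even, $\mathfrak h_0$ has an orthonormal basis $e_1,\dots,e_n$ of vectors fixed by this conjugation such that $\langle e_i,\omega e_j\rangle=\omega_i\delta_{ij}$, with $\omega_i>0$. The functions $\Xi_i(x):=g\langle e_i,h_x\rangle$ are real, smooth and bounded.

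We identify the Fock space over $\mathfrak h_0$ with the Gaussian $L^2$ space over $\R^n$, with $a(e_i)=\partial_i$ and $a(e_i)+a^*(e_i)=\xi_i$. On this subspace, the form of $\mathbb H_N$ is that of
\begin{equation*}
\sum_i\omega_i\partial_i^*\partial_i+H_{\mathrm{el}}+\sum_j\Xi_\xi(x_j),\qquad\Xi_\xi:=\sum_i\xi_i\Xi_i .
\end{equation*}
We have $\Xi_\xi=(1-\Delta)\Theta$ with $\Theta_i(x)=g\langle e_i,(1+k^2)^{-1}h_x\rangle$. By Bessel's inequality, $\Theta$ satisfies the assumption of Lemma \ref{lm:random}. Moreover, for $f\in\R^n$ and $\zeta:=\frac12\sum_if_ie_i$,
\begin{equation}\label{eq:classical}
\frac14\sum_i\omega_if_i^2+\int\Xi_f\,\rho_u=\int\omega|\zeta|^2+2g\Real\int v\zeta\,\overline{\hat\rho_u}\ge-\int W|\hat\rho_u|^2 .
\end{equation}

\medskip

\noindent\textbf{Step 2}: We localize the particles.

By Lemma \ref{lm:partition} and the IMS formula, at the cost of an error $C_0NR^{-2}$, we may replace $\Psi$ by one of the vectors $F_Y\Psi$, which have the same statistics. We normalize it and still call it $\Psi$. Let $\mathcal U_Y$ be the set of $u\in\mathcal U$ which vanish outside the support of $F_Y$, and let
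\begin{equation*}
\Lambda(\xi):=\inf_{u\in\mathcal U_Y}\Big\{\langle u,H_{\mathrm{el}}u\rangle+\int\Xi_\xi\,\rho_u\Big\}.
\end{equation*}
This function is Lipschitz. The function $F(\xi):=\|\Psi(\xi)\|_{\mathcal H_{\mathrm{el}}}$ satisfies $|\partial_iF|\le\|\partial_i\Psi\|_{\mathcal H_{\mathrm{el}}}$. Hence Lemma \ref{lm:transport} and \eqref{eq:classical} imply that
\begin{equation}\label{eq:quenched}
\langle\Psi,\mathbb H_N\Psi\rangle\ge\EE\inf_{u\in\mathcal U_Y}\Big\{\langle u,H_{\mathrm{el}}u\rangle-\int W|\hat\rho_u|^2+\int\Xi_\xi\,\rho_u\Big\}.
\end{equation}

\medskip

\noindent\textbf{Step 3}: We estimate the random potential.

Let $Z^*(y)$ be the maximum of $Z$ over the ball of radius $2R$ centered at $y$. For $u\in\mathcal U_Y$, Lemmas \ref{lm:random} and \ref{lm:partition} give
\begin{equation*}
\varepsilon T(u)+\int\Xi_\xi\,\rho_u\ge-\int Z\rho_u\ge-\sum_{j=1}^NZ^*(y_j).
\end{equation*}
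The points $y_j$ do not depend on $\xi$, and $Z^*(y)$ is a maximum over at most $C_0R^3$ cubes. Hence $\EE Z^*(y_j)\le C_rR^{3/r}(\varsigma+\varepsilon^{-3}\varsigma^4)$. Inserting this into \eqref{eq:quenched}, we obtain
\begin{equation*}
E_N\ge E_N^{\qc}(\varepsilon)-C_rN\big(R^{-2}+R^{3/r}(\varsigma+\varepsilon^{-3}\varsigma^4)\big).
\end{equation*}
The first claim follows with $R=1$. If $\sigma\le\varepsilon$, then $\varsigma+\varepsilon^{-3}\varsigma^4\le18\sigma$, and we take $R=\sigma^{-1/2}$ and $r$ large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PT}]
For the Fr\"ohlich model, a dilation shows that $E_N^{\qc}(\varepsilon)=(1-\varepsilon)^{-1}E_N^{\PT}(\alpha,U)$. This proves (i).

Measuring lengths in units of $\alpha^{-1}$ turns $\alpha^{-2}\mathbb H_N$ into the Hamiltonian with $\omega=\alpha^{-2}$, $g=\alpha^{-1}$, the same $v$, and $\mathcal V=\alpha^{-1}UV_C$. For this model $\sigma=\alpha^{-1}$. Theorem \ref{thm:compare} with $\varepsilon=\alpha^{-1}$ yields
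\begin{equation*}
E_N(\alpha,U)\ge(1-\alpha^{-1})^{-1}E_N^{\PT}(\alpha,U)-C_\eta\alpha^{1+\eta}N .
\end{equation*}
By subadditivity, $E_N^{\PT}\le NE_1^{\PT}=-c\alpha^2N$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fermions}]
As in \cite{GM}, we use the Lieb--Oxford inequality $X_0(u)\ge-C_0\int\rho_u^{4/3}$ and the Lieb--Thirring inequality $T(u)\ge c_q\int\rho_u^{5/3}$, see \cite{LSe}. They imply that $T(u)+2\alpha X_0(u)\ge-C_q\alpha^2N$, so that $E_N^{\PT}(\alpha,2\alpha)=\alpha^2E_N^{\PT}(1,2)\ge-C_q\alpha^2N$. Both statements now follow from Corollary \ref{cor:PT}.
\end{proof}

From now on we consider bosons. Since $C(\varepsilon,\sqrt\alpha)$ depends neither on $N$ nor on $U$, Corollary \ref{cor:PT}(i) shows that it suffices to prove Theorems \ref{thm:dyson} and \ref{thm:exponent} for the Pekar--Tomasevich energy. By scaling,
\begin{equation}\label{eq:scaling}
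\begin{split}
&E_N^{\PT}(\alpha,U)=U^2\,\mathcal E_N(\delta),\qquad\delta:=1-\frac{2\alpha}{U},\\
&\mathcal E_N(\delta):=\inf_u\big\{T(u)+X_0(u)+\delta D(\rho_u)\big\}.
\end{split}
\end{equation}

\subsection{Lower bound on the indirect energy}\label{subsec:lower}

In the next proposition, $\lambda$ is a length. It will be of the order of the Foldy length $\rho^{-1/4}$.

\begin{proposition}\label{prop:lda}
Let $0<\varepsilon<\frac1{10}$ and $L\ge1$. There is $\lambda_0>0$ with the following property. Let $u$ be a normalized $N$-particle state and suppose that
\begin{equation*}
0<\lambda\le\min(\lambda_0,N^{-2/5}),\qquad0\le\lambda m\le\varepsilon/2,\qquad\lambda^8T(u)^3\le LN .
\end{equation*}
Let $\rho_<$ be the density of $\Pi\gamma_u\Pi$, where $\Pi:=\mathbf 1_{|p|\le\varepsilon^2/(2\lambda)}$. Then
\begin{equation*}
T(u)+X_m(u)\ge(1-2\varepsilon)\int|\nabla\sqrt{\rho_<}|^2-(1+C_0\varepsilon)I_0\int\rho_u^{5/4}-C_0\varepsilon\frac N\lambda .
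\end{equation*}
\end{proposition}

\begin{proof}
Let $\tilde u(x):=\lambda^{3N/2}u(\lambda x)$ and $\mu:=\lambda\rho_{\tilde u}$. Then
\begin{equation*}
\lambda^2\big(T(u)+X_m(u)\big)=T(\tilde u)+\lambda X_{\lambda m}(\tilde u),\qquad\int\mu^{5/4}=\lambda^2\int\rho_u^{5/4},
\end{equation*}
and, by \eqref{eq:sobolev},
\begin{equation}\label{eq:L3}
\int\mu^3\le C\lambda^9T(u)^3\le CL\lambda N\le CL\lambda^{-3/2}.
\end{equation}
Fix $\chi$ as in Section \ref{subsec:loc}, with $\chi\le2$. Fix $s$ so large that Lemma \ref{lm:slideT} holds, $\varepsilon s\ge c_\chi$ and $\varepsilon^3s^3\ge16\pi$. Lemma \ref{lm:slideV} with $M=\varepsilon$, Lemma \ref{lm:slideT} and the Hoffmann-Ostenhof inequality give
\begin{equation*}
T(\tilde u)+\lambda X_{\lambda m}(\tilde u)\ge(1-2\varepsilon)\lambda^2\int|\nabla\sqrt{\rho_<}|^2+s^{-3}\int\langle\tilde u,H_z\tilde u\rangle\diff z-\frac{\varepsilon\lambda N}2,
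\end{equation*}
where $H_z:=\sum_j(K_z)_j+\lambda\VV[\chi_zY_\varepsilon\chi_z]$.

The form of $H_z$ splits according to the set of particles which lie in $B_z$. When there are $n$ of them, it is the operator $H^{(n)}$ of Proposition \ref{prop:box}, with background $\rho_{\tilde u}$. The parameters of that proposition are
\begin{equation*}
\beta(z)=\|\mu\|_{L^3(B_z)},\qquad\bar\nu(z)=\int\chi_z\mu\Big/\int\chi_z,
\end{equation*}
and $\beta(z)\le\lambda^{-1}$ for small $\lambda$, by \eqref{eq:L3}. The mean number of particles in $B_z$ is $n(z):=\int_{B_z}\rho_{\tilde u}\le C\beta(z)/\lambda$, and $s^{-3}\int n(z)\diff z=N$. We use \eqref{eq:boxsharp} when $\beta(z)\le\lambda^{-1/4}$ and \eqref{eq:boxcrude} otherwise. This gives
\begin{equation*}
s^{-3}\int\langle\tilde u,H_z\tilde u\rangle\diff z\ge-(1+C_0\varepsilon)I_0\int\bar\nu^{5/4}-C_0\varepsilon\lambda N-C\lambda^{-1/3}\int_{\{\beta>\lambda^{-1/4}\}}\beta^{4/3}.
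\end{equation*}
By Jensen's inequality, $\int\bar\nu^{5/4}\le\int\mu^{5/4}$. By \eqref{eq:L3},
\begin{equation*}
\lambda^{-1/3}\int_{\{\beta>\lambda^{-1/4}\}}\beta^{4/3}\le\lambda^{1/12}\int\beta^3\le CL\lambda^{1/12}\,\lambda N .
\end{equation*}
The last term is therefore at most $\varepsilon\lambda N$ if $\lambda_0$ is small, which concludes the proof.
\end{proof}

\begin{corollary}\label{cor:lower}$ $
\begin{enumerate}[label=(\roman*)]
\item For all $N\ge1$, $m\ge0$ and $u$,
\begin{equation}\label{eq:apriori}
\tfrac12T(u)+X_m(u)\ge-C_0\big(N^{7/5}+mN\big).
\end{equation}
\item Consider a sequence of states $u$ and of parameters such that $N\to\infty$, $T(u)=\mathcal O(N^{7/5})$, $N^{-2/5}m\to0$, $N^{4/5}\delta\to\kappa$ and $a\to a_0>0$. Then
\begin{equation*}
\liminf N^{-7/5}\big(T(u)+aX_m(u)+\delta D(\rho_u)\big)\ge a_0^2\,d(\kappa/a_0).
\end{equation*}
\end{enumerate}
\end{corollary}

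\begin{proof}
(i) We apply Proposition \ref{prop:lda} with $\varepsilon=\frac1{20}$, $L=1$ and
\begin{equation*}
\lambda=\min\big(c\,(N^{2/5}+m)^{-1},\ N^{1/8}T(u)^{-3/8}\big),
\end{equation*}
for a small universal $c$. By \eqref{eq:sobolev},
\begin{equation*}
T(u)+X_m(u)\ge-C_0\big(N^{7/8}T(u)^{3/8}+N^{7/5}+mN\big).
\end{equation*}
After a dilation, the same bound holds with $\frac14T(u)$ on the left. Young's inequality then gives \eqref{eq:apriori}.

(ii) By a dilation we may assume that $a=1$. Proposition \ref{prop:lda} applies with $\lambda=N^{-2/5}$, any fixed $\varepsilon$, and $N$ large. Let
\begin{equation*}
\phi(y):=N^{-4/5}\rho_u(N^{-1/5}y)^{1/2},
\end{equation*}
and define $\phi_<$ likewise from $\rho_<$. Then $\|\phi\|_{L^2}=1$, both functions are bounded in $H^1$, and $N^{-7/5}(T(u)+X_m(u)+\delta D(\rho_u))$ is at least
\begin{equation*}
(1-2\varepsilon)\int|\nabla\phi_<|^2-(1+C_0\varepsilon)I_0\int\phi^{5/2}+N^{4/5}\delta\,D(\phi^2)-C_0\varepsilon .
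\end{equation*}
By the triangle inequality, $|\sqrt{\rho_u}-\sqrt{\rho_<}|^2$ is at most the density of $(1-\Pi)\gamma_u(1-\Pi)$. Hence
\begin{equation*}
\|\phi-\phi_<\|_{L^2}^2\le4\varepsilon^{-4}\lambda^2T(u)/N\to0 .
\end{equation*}
By interpolation, $\phi-\phi_<\to0$ in $L^{5/2}\cap L^{12/5}$. We may therefore replace $\phi$ and $\phi_<$ by $\phi_</\|\phi_<\|_{L^2}$, up to an error $o(1)$. The lower limit is thus at least $d(\kappa)-C\varepsilon$, with $C$ independent of $\varepsilon$.
\end{proof}

\subsection{Dyson's law}\label{subsec:dyson}

In view of \eqref{eq:scaling}, the next proposition implies Theorem \ref{thm:dyson}. The inequality $d(0)<0$ follows by dilating a fixed function.

\begin{proposition}\label{prop:dyson}
If $N\to\infty$ and $N^{4/5}\delta\to\kappa$, then $N^{-7/5}\mathcal E_N(\delta)\to d(\kappa)$.
\end{proposition}

\begin{proof}
We have $\mathcal E_N(\delta)<0$. By \eqref{eq:apriori} and \eqref{eq:sobolev}, a state of negative energy satisfies $\frac12T(u)\le CN^{7/5}+CN^{7/10}T(u)^{1/2}$, so that $T(u)=\mathcal O(N^{7/5})$. The lower bound then follows from Corollary \ref{cor:lower}(ii).

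For the upper bound, we set $\lambda=N^{-2/5}$ and measure lengths in units of $\lambda$. For every $n$,
\begin{equation}\label{eq:rescaled}
\lambda^2\mathcal E_n(\delta)=\inf_u\big\{T(u)+\lambda\langle u,V_Cu\rangle-\lambda(1-\delta)D(\rho_u)\big\}.
\end{equation}
Let $\phi\in C_0^\infty(\R^3)$ be non-negative, with $\int\phi^2<1$, and let $\psi(x):=\lambda^{-1/2}\phi(\lambda^{1/2}x)$. Then $\int\psi^2=N\int\phi^2$. Fix $\varepsilon>0$.

\medskip

\noindent\textbf{Step 1}: We construct the pair excitations in one cube.

For $0\le\nu\le\max\phi^2$, define $r(k)\ge0$ by $\tanh2r=4\pi\nu/(k^4+4\pi\nu)$ on an annulus $M^{-1}\le|k|\le M$, and $r=0$ elsewhere. Set $\gamma_\nu:=\sinh^2r$ and $\zeta_\nu:=-\sinh r\cosh r$. On the annulus,
\begin{equation*}
k^2\gamma_\nu+\frac{4\pi\nu}{k^2}(\gamma_\nu+\zeta_\nu)=-\frac12G\Big(k^2,\frac{4\pi\nu}{k^2}\Big).
\end{equation*}
Let $0\le\theta\le1$ be smooth and supported in the open unit cube, and let $\theta_s:=\theta(\cdot/s)$. The operators $\gamma:=\theta_s\gamma_\nu(p)\theta_s$ and $\zeta:=\theta_s\zeta_\nu(p)\theta_s$ have real bounded kernels, and
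\begin{equation*}
\begin{pmatrix}\gamma&\zeta\\ \zeta&1+\gamma\end{pmatrix}\ge0 .
\end{equation*}
They are thus the one-body density matrix and the pairing function of a centered quasi-free state, possibly mixed, over the cube of side $s$ (see \cite[Appendix A]{LNSS}). As $s\to\infty$, uniformly in $\nu$,
\begin{equation*}
s^{-3}\Big(\Tr(-\Delta\gamma)+\nu\iint\frac{(\gamma+\zeta)(x,y)}{|x-y|}\diff x\diff y\Big)\to-\frac{\int\theta^2}{2}\int_{M^{-1}\le|k|\le M}G\Big(k^2,\frac{4\pi\nu}{k^2}\Big)\dk .
\end{equation*}
By \eqref{eq:foldy}, we can fix $M$, $\theta$ and $s$ such that the left-hand side is at most $-I_0\nu^{5/4}+\varepsilon$ for all these $\nu$.

\medskip

\noindent\textbf{Step 2}: We compute the energy of a state in the Fock space of the particles.

We cover the support of $\psi$ by $\mathcal O(\lambda N)$ disjoint cubes of side $s$. In the cube centered at $z$, we use the state of Step 1 with $\nu=\lambda\psi(z)^2$. We take the product of these states, denote again by $\gamma,\zeta$ the corresponding direct sums, and displace the product state by the Weyl operator of $\psi$. The resulting state has density $\rho=\psi^2+\gamma(x,x)$. By Wick's theorem,
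\begin{equation*}
\langle V_C\rangle-D(\rho)=\iint\frac{\psi(x)\psi(y)(\gamma+\zeta)(x,y)+\frac12(\gamma^2+\zeta^2)(x,y)}{|x-y|}\diff x\diff y ,
\end{equation*}
where the squares are taken pointwise. Only points $x,y$ of the same cube contribute. For such points $\lambda\psi(x)\psi(y)=\nu+\mathcal O(\lambda^{1/2})$. The terms $\gamma^2+\zeta^2$ give $\mathcal O(1)$ per cube. Since $\lambda N=\lambda^{-3/2}$ and $\delta=(\kappa+o(1))\lambda^2$, summing over the cubes yields
\begin{equation}\label{eq:trial}
\int|\nabla\psi|^2+\Tr(-\Delta\gamma)+\lambda\langle V_C\rangle-\lambda(1-\delta)D(\rho)\le\lambda N\big(\mathcal D_\kappa(\phi)+C_\phi\varepsilon+o(1)\big).
\end{equation}

\medskip

\noindent\textbf{Step 3}: We fix the number of particles.

Let $p_n$ be the probability of having $n$ particles in this state. Since $D$ is convex, \eqref{eq:rescaled} shows that the left-hand side of \eqref{eq:trial} is at least $\lambda^2\sum_np_n\mathcal E_n(\delta)$. The sequence $\mathcal E_n(\delta)$ is non-positive and non-increasing, by subadditivity, and $\mathcal E_n(\delta)\ge-Cn^3$, by \eqref{eq:sobolev}. Hence
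\begin{equation*}
\sum_np_n\mathcal E_n(\delta)\ge\mathcal E_N(\delta)-C\sum_{n>N}p_nn^3 .
\end{equation*}
The particle number has mean $N\int\phi^2+\mathcal O(\lambda N)\le(1-c)N$. It is a sum of $\mathcal O(\lambda N)$ independent variables, one for each cube. By Wick's theorem, their centered moments of order $l$ are $\mathcal O(\lambda^{-l/2})$. Its centered moment of order $8$ is therefore $\mathcal O(N^4)$, and $\sum_{n>N}p_nn^3=\mathcal O(N^{-1})$.

As $\lambda N=\lambda^2N^{7/5}$, we obtain $\limsup N^{-7/5}\mathcal E_N(\delta)\le\mathcal D_\kappa(\phi)+C_\phi\varepsilon$. We conclude by letting $\varepsilon\to0$ and optimizing over $\phi$.
\end{proof}

\subsection{Energy per particle near the critical repulsion}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
Since $d(0)<0$, we have $d(\kappa)<0$ for small $\kappa>0$, so that $d_*<0$. For $\|\phi\|_{L^2}=1$, the duality between $\dot H^1$ and $\dot H^{-1}$ gives
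\begin{equation*}
\Big(\int|\phi|^{5/2}\Big)^2\le\int|\phi|^3\le C_0\|\nabla\phi\|_{L^2}D(|\phi|^2)^{1/2}.
\end{equation*}
Hence $\mathcal D_\kappa(\phi)\ge\inf_{x\ge0}(2\sqrt\kappa\,x^2-C_0x)$, and $d_*$ is finite.

By \eqref{eq:scaling}, it remains to show that $\delta^{1/2}\inf_NN^{-1}\mathcal E_N(\delta)\to d_*$ as $\delta\downarrow0$. The upper bound follows from Proposition \ref{prop:dyson} with $N=\lfloor(\kappa/\delta)^{5/4}\rfloor$ and $\kappa>0$ arbitrary. For the lower bound, we cut the system into cubes whose side is a large multiple of $\delta^{1/4}$.

\medskip

\noindent\textbf{Step 1}: We localize to a cube.

Let $0\le\theta\le1$ be smooth and supported in the open unit cube, with $a_0:=\int\theta^2/\int\theta^4\in[1,\frac32]$. Fix $R\ge1$ and set
\begin{equation*}
\chi:=\theta^2/\|\theta^2\|_{L^2},\qquad s:=R\delta^{1/4},\qquad m:=c_\chi/s,\qquad\theta_z:=\theta((\cdot-z)/s).
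\end{equation*}
We write $\langle\,\cdot\,\rangle_z$ for the integral with respect to the measure $(s^3\int\theta^2)^{-1}\diff z$. For an $N$-particle state $u$, the energy in \eqref{eq:scaling} equals $T(u)+(1-\delta)X_0(u)+\delta\langle u,V_Cu\rangle$. The IMS formula, Lemma \ref{lm:slideV} and the bound $\langle\theta_z(x)^2\theta_z(y)^2\rangle_z\le1$ show that
\begin{align*}
T(u)&\ge\big\langle\Tr(-\Delta\,\theta_z\gamma_u\theta_z)\big\rangle_z-C_\theta Ns^{-2},\\
X_0(u)&\ge a_0\big\langle\langle u,\VV[\theta_z^2Y_m\theta_z^2]u\rangle\big\rangle_z-mN/2,\\
V_C&\ge\Big\langle\sum_{i<j}\theta_z(x_i)^2\theta_z(x_j)^2|x_i-x_j|^{-1}\Big\rangle_z .
\end{align*}

We now use geometric localization, see \cite{Le}. For a subset $J$ of $\{1,\dots,N\}$ and fixed positions $y$ of the other particles, consider the function
\begin{equation*}
x_J\mapsto\prod_{j\in J}\theta_z(x_j)\prod_{j\notin J}\big(1-\theta_z(y_j)^2\big)^{1/2}\,u(x_J,y).
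\end{equation*}
Let $\psi$ be this function after normalization, and give it the weight of its squared norm. This defines a probability measure on states $\psi$ of $n=|J|$ particles in $B_z$. The mean of $\gamma_\psi$ is $\theta_z\gamma_u\theta_z$, and the mean of the two-body density of $\psi$ is $\theta_z(x)^2\theta_z(y)^2$ times that of $u$. Since $D_m$ is convex, $\langle u,\VV[\theta_z^2Y_m\theta_z^2]u\rangle$ is at least the mean of $X_m(\psi)$. Finally $\langle\int\theta_z^2\rho_u\rangle_z=N$. Altogether,
\begin{equation}\label{eq:droplets}
\begin{split}
&\frac{\mathcal E_N(\delta)}N\ge\inf_{n\ge1,\,\psi}\frac{\mathcal F(\psi)}{n}-\frac m2-\frac{C_\theta}{s^2},\\
&\mathcal F(\psi):=T(\psi)+a_0(1-\delta)X_m(\psi)+\delta\langle\psi,V_C\psi\rangle,
\end{split}
\end{equation}
where the infimum is over the normalized $n$-particle states supported in a cube of side $s$.

\medskip

\noindent\textbf{Step 2}: We prove that $\liminf_{\delta\downarrow0}\delta^{1/2}\inf_{n,\psi}\mathcal F(\psi)/n\ge a_0^{5/2}d_*$.

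Since $d_*<0$, it suffices to consider a sequence $\delta\to0$ and states $\psi$ with $\mathcal F(\psi)\le0$. By \eqref{eq:apriori},
\begin{equation}\label{eq:Fbound}
0\ge\mathcal F(\psi)\ge\frac14T(\psi)-C_0\big(n^{7/5}+mn\big)+\frac{\delta\,n(n-1)}{4s}.
\end{equation}
As $m$ and $s^{-1}$ are of order $\delta^{-1/4}$, it follows that $\ell:=\delta n^{4/5}$ is bounded. Along a subsequence, $\ell\to\ell_0$. If $\ell_0=0$, then $\delta^{1/2}\mathcal F(\psi)/n\to0$ by \eqref{eq:Fbound}.

If $\ell_0>0$, then $n\to\infty$, $n^{-2/5}m\to0$, and $T(\psi)=\mathcal O(n^{7/5})$ by \eqref{eq:Fbound}. Using \eqref{eq:apriori} again,
\begin{equation*}
\delta\langle\psi,V_C\psi\rangle=\delta D(\rho_\psi)+\delta X_0(\psi)\ge\delta D(\rho_\psi)-o(n^{7/5}).
\end{equation*}
Corollary \ref{cor:lower}(ii) now gives
\begin{equation*}
\liminf\frac{\delta^{1/2}\mathcal F(\psi)}{n}=\sqrt{\ell_0}\,\liminf\frac{\mathcal F(\psi)}{n^{7/5}}\ge\sqrt{\ell_0}\;a_0^2\,d(\ell_0/a_0)\ge a_0^{5/2}d_* .
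\end{equation*}

Inserting Step 2 into \eqref{eq:droplets}, we obtain
\begin{equation*}
\liminf_{\delta\downarrow0}\ \delta^{1/2}\inf_N\frac{\mathcal E_N(\delta)}N\ge a_0^{5/2}d_*-C_\theta R^{-2}.
\end{equation*}
We let $R\to\infty$, and then let $\theta$ tend to the indicator function of the unit cube, so that $a_0\to1$. This concludes the proof.
\end{proof}

\appendix

\section{The energy in a box with an arbitrary background}\label{app:box}

Let $0<\varepsilon<\frac1{10}$, $\chi\le2$ and $s$ be fixed, with $\varepsilon^3s^3\ge16\pi$. We use the notations of Section \ref{subsec:loc} and drop the index $z$. Thus $B$ is a cube of side $s$, $\chi$ stands for $\chi_z$, and $w:=\chi Y_\varepsilon\chi$. Given $\lambda>0$ and a non-negative background $\rho\in L^3(B)$, we consider
\begin{equation*}
H^{(n)}:=\sum_{j=1}^nK_j+\lambda\VV[w]\qquad\text{on }L^2(B^n),
\end{equation*}
and we set
\begin{equation*}
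\beta:=\lambda\|\rho\|_{L^3(B)},\qquad\bar\nu:=\lambda\int\chi\rho\Big/\int\chi .
\end{equation*}
In this appendix $C$, $c$ and $o(1)$ may depend on $\varepsilon$, $s$ and $\chi$, but not on $n$ or $\rho$. The symbol $o(1)$ refers to the limit $\lambda\to0$.

\begin{proposition}\label{prop:box}
For $\lambda$ small enough, $\beta\le\lambda^{-1}$ and all $n\ge0$,
\begin{equation}\label{eq:boxcrude}
H^{(n)}\ge-C\lambda^{2/3}(1+\beta)^{1/3}n .
\end{equation}
If moreover $\beta\le\lambda^{-1/4}$, then
\begin{equation}\label{eq:boxsharp}
H^{(n)}\ge-(1+C_0\varepsilon)I_0\,s^3\bar\nu^{5/4}-C_0\varepsilon\lambda n .
\end{equation}
\end{proposition}

\begin{proof}
Since $H^{(0)}\ge0$, we assume that $n\ge1$. Set
\begin{equation*}
b:=1+\beta,\qquad\nu:=\lambda n/s^3,\qquad n_+:=\sum_jQ_j,\qquad\TT:=-\sum_j\Delta^{\mathrm N}_j\ge\pi^2s^{-2}n_+ .
\end{equation*}
For a measure $\tau$ on $B$, let $\|\tau\|_w^2:=\iint w\diff\tau\diff\tau$. We divide the proof into several steps.

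\medskip

\noindent\textbf{Step 1}: We prove that
\begin{equation}\label{eq:step1}
H^{(n)}\ge\frac\varepsilon2\TT+c\lambda\Big(\sum_j\chi(x_j)-\int\chi\rho\Big)^2-C\lambda^{2/3}b^{1/3}n ,
\end{equation}
which implies \eqref{eq:boxcrude}.

Let $M:=(b/\lambda)^{1/3}\ge1$ and write $w=w'+w''$, with $w'=\chi(Y_\varepsilon-Y_M)\chi$ and $w''=\chi Y_M\chi$. We have $\hat Y_\varepsilon-\hat Y_M\ge c(1+k^2)^{-2}$. Testing $\chi\tau$ against a function of $C_0^\infty(\R^3)$ equal to $1$ on $B$, we deduce that
\begin{equation}\label{eq:neutral}
\iint w'\diff\tau\diff\tau\ge c\Big(\int\chi\diff\tau\Big)^2 .
\end{equation}
Since $w'(x,x)\le4M$, \eqref{eq:onsager} gives
\begin{equation*}
\VV[w']\ge c\Big(\sum_j\chi(x_j)-\int\chi\rho\Big)^2-2Mn .
\end{equation*}
In $\VV[w'']$ we drop the two positive terms. What remains is $-\sum_jS(x_j)$, with $S=\chi\,(Y_M*(\chi\rho))$ and $\|S\|_{L^{3/2}}\le CM^{-2}\beta/\lambda$. By Sobolev's inequality in $B$,
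\begin{equation*}
\lambda\VV[w'']\ge-CM^{-2}\beta\,(n+\TT).
\end{equation*}
Now $M^{-2}\beta\le\lambda M=\lambda^{2/3}b^{1/3}=o(1)$, and \eqref{eq:step1} follows.

\medskip

\noindent\textbf{Step 2}: We prove that $H^{(n)}\ge0$ if $\nu\ge Cb$, for $C$ large enough.

On $L^2(B)$ we have $Q+\chi\ge c$, because $\langle\varphi,\chi\varphi\rangle>0$. Hence $\TT+\sum_j\chi(x_j)\ge cn$. Using $\lambda x^2\ge2x-\lambda^{-1}$ and $\int\chi\rho\le C\beta/\lambda$ in \eqref{eq:step1}, we get $H^{(n)}\ge(c-o(1))n-Cb/\lambda$. This proves the claim.

From now on we assume that $\nu\le Cb$ and $\beta\le\lambda^{-1/4}$. We set $n_*:=\lambda^{-7/10}$, so that $\lambda bn_*=o(1)$.

\medskip

\noindent\textbf{Step 3}: We reduce the proof of \eqref{eq:boxsharp} to states with $n_+\le2n_*$.

Let $f_1,f_2$ be smooth, with $f_1^2+f_2^2=1$, $f_1=1$ on $(-\infty,1]$ and $f_1=0$ on $[2,\infty)$. The kinetic energy commutes with $n_+$. Let $V_l$, $l=\pm1,\pm2$, be the part of $\lambda\VV[w]$ which changes $n_+$ by $l$. Every two-body term of $V_l$ contains a factor $w(x_i,x_j)P_i$ or its adjoint. This operator is bounded, since $\sup_y\int w(x,y)^2\diff x\le C$. Moreover $|\int w(x,y)\rho(y)\diff y|\le C\beta/\lambda$. Hence $\|V_l\|\le C\lambda n(n+\beta/\lambda)\le Cbn$. As in \cite{LS1,LNSS}, we have
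\begin{multline*}
H^{(n)}-\sum_{i=1,2}f_i\Big(\frac{n_+}{n_*}\Big)H^{(n)}f_i\Big(\frac{n_+}{n_*}\Big)
=\frac12\sum_{l}\sum_{i=1,2}V_l\,\Big(f_i\Big(\frac{n_++l}{n_*}\Big)-f_i\Big(\frac{n_+}{n_*}\Big)\Big)^2 .
\end{multline*}
The norm of the right-hand side is at most $Cbn\,n_*^{-2}\le C\lambda^{23/20}n=o(1)\lambda n$.

On states with $n_+\ge n_*$, \eqref{eq:step1} gives
\begin{equation*}
H^{(n)}\ge cn_*-C\lambda^{-1/3}b^{4/3}\ge c\lambda^{-7/10}-C\lambda^{-2/3}\ge0 .
\end{equation*}
It remains to consider a normalized state $\Psi$ with $n_+\le2n_*$. We denote its expectations by $\langle\,\cdot\,\rangle$.

\medskip

\noindent\textbf{Step 4}: We isolate the quadratic part of the interaction.

Let $\bar w(x):=\int w(x,y)\varphi(y)^2\diff y$ and $\bar w_0:=\int\bar w\varphi^2$. We have $0\le\bar w\le16\pi\varepsilon^{-2}s^{-3}\le\varepsilon$. Define
\begin{gather*}
\tilde w(x,y):=w(x,y)-\bar w(x)-\bar w(y)+\bar w_0,\qquad\tau:=n\varphi^2-\rho,\\
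\Phi(x):=\int w(x,y)\tau(y)\diff y,\qquad\tilde\Phi:=\Phi-\int\Phi\varphi^2 .
\end{gather*}
A direct computation shows that
\begin{equation}\label{eq:split}
\VV[w]=\sum_{i<j}\tilde w(x_i,x_j)+\sum_j\tilde\Phi(x_j)+\frac12\|\tau\|_w^2-\sum_j\Big(\bar w(x_j)-\frac{\bar w_0}2\Big).
\end{equation}
The last term is at least $-\varepsilon n$. In the first two terms, we insert $1=P+Q$ on both sides for each particle involved. Since $P_i\tilde w(x_i,x_j)P_i=0$ and $P\tilde\Phi P=0$, at least one $Q$ occurs for each of these particles.

The terms with four $Q$'s are at least $-\varepsilon n_+^2$, because $\tilde w\ge-2\varepsilon$. Multiplied by $\lambda$, their expectation is at least $-o(1)\langle n_+\rangle$.

The terms with three $Q$'s are $2\Real\sum_{i\ne j}P_iQ_j\tilde w(x_i,x_j)Q_iQ_j$. Since $\tilde w(x_i,x_j)P_i$ is bounded, the Cauchy--Schwarz inequality bounds $\lambda$ times their expectation, in absolute value, by
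\begin{equation*}
C\lambda\Big(\sum_{i\neq j}\|P_iQ_j\Psi\|^2\Big)^{\frac12}\Big(\sum_{i\ne j}\|Q_iQ_j\Psi\|^2\Big)^{\frac12}\le C\lambda(nn_*)^{\frac12}\langle n_+\rangle\le C(\lambda bn_*)^{\frac12}\langle n_+\rangle .
\end{equation*}

Next, $\|\tilde\Phi\|_{L^3(B)}\le C\|Y_\varepsilon*(\chi\tau)\|_{H^1}\le C\|\tau\|_w$ and $\|Qf\|_{L^6(B)}\le C\|\nabla f\|_{L^2(B)}$. Therefore
\begin{equation*}
\lambda\Big|\Big\langle\sum_j(Q\tilde\Phi Q)_j\Big\rangle\Big|\le C\lambda\|\tau\|_w\langle n_+\rangle^{\frac12}\langle\TT\rangle^{\frac12}\le C(\lambda bn_*)^{\frac12}\Big(\frac\lambda b\|\tau\|_w^2+\langle\TT\rangle\Big).
\end{equation*}

In the remaining terms, each particle involved carries one $P$ and one $Q$. There we may replace $\tilde w$ by $w$ and $\tilde\Phi$ by $\Phi$. Let
\begin{equation*}
e_k:=\chi e^{ikx},\qquad f_k:=Q(e_k\varphi),\qquad A_k:=\sum_j\big(|\varphi\rangle\langle f_k|\big)_j,\qquad\tau_k:=\int e_k\tau .
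\end{equation*}
Since $w(x,y)=\int\hat Y_\varepsilon(k)e_k(x)\overline{e_k(y)}\dk$, these terms, together with $\frac12\|\tau\|_w^2$, are equal to
\begin{equation*}
\int\hat Y_\varepsilon\Big(A_k^*A_k+\Real(A_{-k}A_k)+2\Real(\tau_kA_k)+\frac12|\tau_k|^2\Big)\dk-\sum_j(QO Q)_j ,
\end{equation*}
where $O$ is the operator of kernel $\varphi(x)w(x,y)\varphi(y)$. By Schur's test, $\|O\|\le\varepsilon$. The integrals converge absolutely as forms, since $\hat Y_\varepsilon\in L^2$, $\|A_k\|\le n$ and $\int(1+k^2)\|A_k\Psi\|^2\diff k<\infty$ on the form domain.

For the kinetic energy we use $-\frac\varepsilon2\Delta^{\mathrm N}\ge c_1Q\chi^2Q$, with $c_1:=\varepsilon\pi^2/(8s^2)$. We also have
\begin{equation*}
Q\chi(t(p)+c_1)\chi Q=s^3\int(t(k)+c_1)|f_k\rangle\langle f_k|\dk,\qquad A_k^*A_k\le n\sum_j\big(|f_k\rangle\langle f_k|\big)_j .
\end{equation*}
The other half of $\varepsilon\TT$ absorbs the errors $o(1)\langle n_+\rangle$ and $o(1)\langle\TT\rangle$. Setting
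\begin{equation*}
\mathcal B(k):=\lambda\hat Y_\varepsilon(k),\qquad\mathcal A(k):=\frac{s^3}{n}(t(k)+c_1)+\mathcal B(k),
\end{equation*}
we arrive at
\begin{equation}\label{eq:step4}
\langle H^{(n)}\rangle\ge\langle H_2\rangle-2\varepsilon\lambda n-o(1)\frac\lambda b\|\tau\|_w^2,
\end{equation}
where
\begin{equation*}
H_2:=\int\Big(\mathcal AA_k^*A_k+\mathcal B\Real(A_{-k}A_k)+2\mathcal B\Real(\tau_kA_k)+\frac{\mathcal B}2|\tau_k|^2\Big)\dk .
\end{equation*}

\medskip

\noindent\textbf{Step 5}: We complete the square.

Let
\begin{equation*}
\mathcal R:=\tfrac12\big(\mathcal A+\sqrt{\mathcal A^2-\mathcal B^2}\big),\qquad r_1:=\frac{\mathcal B}{2\mathcal R},\qquad r_2:=\frac{\mathcal B}{\mathcal R(1+r_1)} .
\end{equation*}
Then $\mathcal R(1+r_1^2)=\mathcal A$ and $\mathcal R(1+r_1)^2=\mathcal A+\mathcal B$. Set $d_k:=A_k+r_1A_{-k}^*+r_2\overline{\tau_k}$. Using the symmetry $k\mapsto-k$ and $\tau_{-k}=\overline{\tau_k}$, we find
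\begin{equation*}
H_2=\int\Big(\mathcal R\,d_k^*d_k-\frac12\big(\mathcal A-\sqrt{\mathcal A^2-\mathcal B^2}\big)[A_k,A_k^*]+\frac{\mathcal B}2\,\frac{\mathcal A-\mathcal B}{\mathcal A+\mathcal B}\,|\tau_k|^2\Big)\dk .
\end{equation*}
We have $[A_k,A_k^*]\le n\|f_k\|^2\le n$, since $\int\chi^2\varphi^2=1$. Moreover
\begin{equation*}
n\big(\mathcal A-\sqrt{\mathcal A^2-\mathcal B^2}\big)=s^3G(t+c_1,\nu\hat Y_\varepsilon),\qquad\frac{\mathcal A-\mathcal B}{\mathcal A+\mathcal B}=\frac{t+c_1}{t+c_1+2\nu\hat Y_\varepsilon}\ge\frac cb .
\end{equation*}
For $|k|\le\varepsilon$ we use $G(t+c_1,\nu\hat Y_\varepsilon)\le4\pi\nu/k^2$. For $|k|\ge\varepsilon$ we use $t(k)\ge(1-4\varepsilon)k^2$ and the monotonicity of $G$. By \eqref{eq:foldy} and scaling,
\begin{equation*}
\frac12\int G(t+c_1,\nu\hat Y_\varepsilon)\dk\le\frac{\varepsilon\nu}\pi+(1-4\varepsilon)^{-1/4}I_0\nu^{5/4}.
\end{equation*}
Together with \eqref{eq:step4}, this gives, for small $\lambda$,
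\begin{equation}\label{eq:step5}
\langle H^{(n)}\rangle\ge-(1+C_0\varepsilon)I_0s^3\nu^{5/4}-C_0\varepsilon\lambda n+c\,\frac\lambda b\|\tau\|_w^2 .
\end{equation}

It remains to replace $\nu$ by $\bar\nu$. By \eqref{eq:neutral}, and since $w''$ is positive definite,
\begin{equation*}
\frac\lambda b\|\tau\|_w^2\ge c\,\frac\lambda b\Big(\int\chi\tau\Big)^2\ge\frac{c}{\lambda b}(\nu-\bar\nu)^2 .
\end{equation*}
As $(\nu-\bar\nu)_+\le\nu$, Young's inequality gives
\begin{equation*}
\nu^{5/4}\le(1+\varepsilon)\bar\nu^{5/4}+C(\nu-\bar\nu)_+^{5/4}\le(1+\varepsilon)\bar\nu^{5/4}+\varepsilon\nu+C(\nu-\bar\nu)^2 .
\end{equation*}
Since $\lambda b=o(1)$, the term $C(\nu-\bar\nu)^2$ is absorbed by the last term of \eqref{eq:step5}. This proves \eqref{eq:boxsharp} and concludes the proof of the proposition.
\end{proof}

\end{document}
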